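\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Lp}{\mathrm{L}}
\newcommand{\Cs}{\mathrm{C}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jx}{\langle x\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\numberwithin{equation}{section}

\title[Blow-up of planar flows with sublinear velocity]{Finite-time blow-up for the planar Euler and Navier--Stokes equations with sublinear velocity}
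\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth, sublinearly growing velocities on $\IR^2$, with gradient vanishing at infinity, for which the Euler and Navier--Stokes equations blow up in finite time. The vorticity stays bounded, while the velocity diverges like $(T-t)^{-\beta}$ at every point but one. The time $T$ and the exponent $\beta\in(0,1/2)$ can be prescribed. They are affected neither by the viscosity nor by large perturbations of sublinear power growth. The data grow like $|x|\log\log|x|/\log|x|$, and we show that every smaller growth leads to a global solution. The main tool is a non-local Caccioppoli inequality modulo affine potential flows.
\end{abstract}

\maketitle

\section{Introduction}

\noindent We study the Cauchy problem
\begin{align}\label{Eq: NS}
\left\{\begin{aligned}
\partial_t u+\dv(u\otimes u)-\nu\Delta u+\nabla\phi&=0&&\text{in }(0,T)\times\IR^2,\\
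\dv(u)&=0&&\text{in }(0,T)\times\IR^2,\\
u(0)&=u_0&&\text{in }\IR^2
\end{aligned}\right.
\end{align}
with viscosity $\nu\geq0$ for initial velocities that are unbounded at infinity. The vorticity $\omega=\curl u=\partial_1u_2-\partial_2u_1$ obeys a maximum principle, and in the plane this usually excludes singularities. For flows of finite energy and $\nu=0$ this is the theorem of Yudovich~\cite{Yudovich}. Without decay, however, the Biot--Savart integral for $\nabla u$ diverges at infinity, and a bound on $\omega$ no longer controls the strain.

One may therefore ask whether growth at infinity can destroy two-dimensional global regularity, and at which rate this starts. Bounded velocities are harmless, by Serfati~\cite{Serfati} for $\nu=0$ and by Giga, Matsui, and Sawada~\cite{GMS} and Zelik~\cite{Zelik} for $\nu>0$. For the Euler equations, Benedetto, Marchioro, and Pulvirenti~\cite{BMP} allowed the growth $|x|^\alpha$, $\alpha<1$, if $\omega_0\in\Lp^p\cap\Lp^\infty$ with $\alpha p<2$. For merely bounded vorticity and $\alpha<1/2$, local well-posedness is due to Cozzi and Kelliher~\cite{CozziKelliher} and global well-posedness to Cobb and Koch~\cite{CobbKoch}, who expect that the square root is not the true limit.

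Linear growth, on the other hand, permits blow-up for a trivial reason: $\varsigma(t)(x_1,-x_2)$ solves the equations for every function $\varsigma$. See~\cite{ChaeWolf,CISY,Miller} for this and for less trivial examples, all of which grow at least linearly. Elgindi and Jeong~\cite{ElgindiJeong} rule out such a strain at infinity by an $m$-fold symmetry with $m\geq3$ and obtain global Euler flows of linear growth. A sublinear velocity carries no strain at infinity either. Accordingly, it is proposed in the introduction of~\cite{CozziKelliher} to extend the theorem of Elgindi and Jeong to two-fold symmetric flows, and to flows in a half-plane, that grow slightly less than linearly. As far as we know, no blow-up has been found for a sublinear velocity with bounded vorticity. We show that it does occur, and we determine the growth at which it sets in.

The obstacle to any estimate in this range is the pressure, which feeds all larger scales into the energy balance of a ball. A linear version of this difficulty was overcome by Tolksdorf~\cite{Tolksdorf} for the Stokes resolvent problem with rough coefficients. Building on Kuusi, Mingione, and Sire~\cite{KMS}, he gives up the local Caccioppoli inequality. He bounds the pressure on each dyadic annulus by testing with a gradient field, sums over all scales with geometric weights, and absorbs the pressure tails into this sum. A constant may be subtracted from the velocity on each ball, and the admissible weights are dictated by the decay of the kernel of the Helmholtz projection. We carry this idea over to~\eqref{Eq: NS} with one change: we subtract an affine potential flow instead of a constant. This gains two orders of decay, which is just enough for linear growth. We note that weighted energy estimates also underlie~\cite{CobbKoch,Zelik}, and that oscillations modulo affine functions are used for the local theory in~\cite{ChaeWolf}.

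What the resulting inequality leaves uncontrolled is one complex number per scale, the strain $\sigma$. Isolating this quantity goes back, at small scales, to Kiselev and \v{S}ver\'ak~\cite{KiselevSverak} and Elgindi~\cite{Elgindi}. The following heuristic explains our example. Put $s=\log|x|$. The vorticity $-a(s)\sin4\vartheta$ creates no strain by itself, but it does so when it is strained. To leading order,
\begin{align*}
\partial_t\sigma(t,s)=\int_s^\infty a(s')\,\sigma(t,s')\dd s'.
\end{align*}
A strain seeded at the scale $s$ thus reaches the origin amplified by about $\exp(2\sqrt{tA(s)})$, where $A'=a$. For $a(s)=\log s/s$ this factor is $s^{\sqrt{2t}}$, and at $t=1/2$ it compensates a seed of size $a(s)$.

To formulate the results, put $R_k:=\e^k$, $B_k:=B(0,R_k)$, $\jx_k:=(R_k^2+|x|^2)^{1/2}$ for $k\in\IN_0$, and $\jx:=\jx_0$. Let $\cH$ be the space of fields $x\mapsto c+Sx$ with $S$ symmetric and trace-free. These are the gradients of the harmonic polynomials of degree at most two. Define
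\begin{align*}
\|f\|_k^2:=R_k\int\frac{|f|^2}{\jx_k^5}\dd x,\qquad E_k(f):=\min_{\ell\in\cH}\|f-\ell\|_k,\qquad m_k(f):=\sup_{x\in\IR^2}\frac{|f(x)|}{\jx_k},
\end{align*}
and let $\ell_k(f)$ be the minimizer. Note that $\|f\|_k^2$ is comparable to the sum over scales $\sum_{j\geq k}\e^{k-j}R_j^{-2}\fint_{B_j}|f|^2\dd x$.

\begin{definition}\label{Def: Solution}
A \emph{solution} on $[0,T]$ is a continuous map $u:[0,T]\times\IR^2\to\IR^2$ such that $\dv(u(t))=0$, $\sup_t(\|\omega(t)\|_{\Lp^\infty}+m_0(u(t)))<\infty$, and
\begin{align}\label{Eq: Weak form}
\int(u(t)-u(0))\cdot\Phi\dd x=\int_0^t\!\!\int(u\otimes u-\nu\nabla u):\nabla\Phi\dd x\dd\tau
\end{align}
for all $t$ and all solenoidal $\Phi\in\Cs_c^\infty(\IR^2;\IR^2)$. It is \emph{admissible} if there are $M,\gamma>0$ such that $|u(t,x)|\leq M\jx(\log(\e+|x|))^{-\gamma}$ on $[0,T]\times\IR^2$. Equivalently, $\sup_tm_k(u(t))=O(k^{-\gamma})$. On $[0,T)$, both notions refer to every compact subinterval.
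\end{definition}

Admissibility excludes the examples $\varsigma(t)(x_1,-x_2)$. One ambiguity remains. If $\xi\in\Cs^1$ and $\xi(0)=0$, then $u(t,x+\xi(t))-\xi'(t)$ is again a solution, which we call \emph{equivalent} to $u$. Given $K\in\IN_0$, every solution is equivalent to exactly one \emph{$K$-normalized} solution, i.e., one with $\int_{B_K}u(t)\dd x=0$ for all $t$. Indeed, one has to solve $\xi'=\fint_{B_K}u(t,x+\xi)\dd x$, and the right-hand side is locally Lipschitz in $\xi$ and of linear growth. A change of frame adds a constant to $u_0$, so constants in the data are immaterial.

For a solution we write $E_k(t):=E_k(u(t))$, and likewise for other functionals. Our version of the non-local Caccioppoli inequality is the following.

\begin{theorem}\label{Thm: Caccioppoli}
There is an absolute constant $C$ such that for all $\nu\geq0$, all solutions $u$ on $[0,T]$, all $k\in\IN_0$, and all $t\in[0,T]$
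\begin{align*}
E_k(t)^2+2\nu\int_0^t\|\nabla(u-\ell_k)\|_k^2\dd\tau\leq E_k(0)^2+C\int_0^t(m_k+\nu R_k^{-2})E_k^2\dd\tau.
\end{align*}
In particular,
\begin{align}\label{Eq: Gronwall}
E_k(t)\leq\e^{C\Sigma_k(t)}E_k(0),\qquad\text{where}\quad\Sigma_k(t):=\int_0^t(m_k+\nu R_k^{-2})\dd\tau.
\end{align}
\end{theorem}

We measure the growth of the data by
\begin{align*}
\kappa(u_0):=\limsup_{|x|\to\infty}\frac{|u_0(x)|\log|x|}{|x|\log\log|x|}.
\end{align*}
Fix a non-decreasing $\chi\in\Cs^\infty(\IR)$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[\e,\infty)$, and put $\chi_n(x):=\chi(|x|/R_n)$. If $u_0=\nabla^\perp\Psi_0$ with $\Psi_0(0)=0$, then $u^n$ denotes the global solution of finite energy with the compactly supported datum $u_0^n:=\nabla^\perp((1-\chi_n)\Psi_0)$. We can now state the main result.

\begin{theorem}\label{Thm: Blow-up}
Let $T>0$ and $0<\beta<1/2$. There is a solenoidal $U_0\in\Cs^\infty(\IR^2;\IR^2)$ with $\nabla U_0(x)\to0$ as $|x|\to\infty$ and $\kappa(U_0)\leq C/T$, where $C$ is absolute, that has the following property.

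Let $\nu\geq0$, let $w_0$ be solenoidal with bounded vorticity and $w_0(x)=O(|x|^\alpha)$ for some $\alpha<1$, and let $u_0:=U_0+w_0$. Then~\eqref{Eq: NS} has an admissible solution on $[0,T)$, which is unique up to equivalence. For a suitable $K$, its $K$-normalized representative $u$ satisfies:
\begin{enumerate}
\item $\|\omega(t)\|_{\Lp^\infty}\leq\|\omega_0\|_{\Lp^\infty}$, and the $K$-normalized representatives of the finite-energy flows $u^n$ converge to $u$ locally uniformly on $[0,T)\times\IR^2$.
\item There are symmetric trace-free matrices $S(t)$ and $M\geq1$ such that
\begin{align*}
M^{-1}(T-t)^{-\beta}\leq|S(t)|\leq M(T-t)^{-\beta}\qquad(0\leq t<T)
\end{align*}
and such that $u(t,x)-S(t)x$ is bounded on $[0,T)\times B$ for every ball $B$.
\end{enumerate}
\end{theorem}

Thus $|u(t,x)-u(t,y)|\to\infty$ as $t\to T$ whenever $x\neq y$, and no equivalent solution extends to $[0,T]$. Since $w_0$ may be large, any compactly supported datum with bounded vorticity can be changed outside an arbitrarily large ball so that it blows up at a prescribed time. For $w_0=0$ the datum is invariant under both coordinate reflections, and by uniqueness so is $u$. Its vorticity is then two-fold symmetric, and for $\nu=0$ it restricts to an Euler flow in a half-plane. So blow-up occurs in both settings proposed in~\cite{CozziKelliher}.

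The growth in Theorem~\ref{Thm: Blow-up} cannot be lowered, and the relation between $T$ and $\kappa$ is optimal up to a constant.

\begin{theorem}\label{Thm: Threshold}
There is an absolute constant $c>0$ such that the following holds. Let $\nu\geq0$ and let $u_0$ be solenoidal with bounded vorticity and $\kappa(u_0)<\infty$. Then~\eqref{Eq: NS} has an admissible solution on $[0,c/\kappa(u_0))$, which is unique up to equivalence. In particular, the solution is global if $u_0(x)=o(|x|\log\log|x|/\log|x|)$.
\end{theorem}

Uniqueness is asserted only among admissible solutions. We make no claim about solutions for which $|u|/|x|$ decays more slowly than every negative power of $\log|x|$.

A few conventions remain to be fixed. The letter $C$ stands for absolute constants. The letter $M$ stands for constants that may depend on $\nu$, on the data, and on given solutions, but not on the indices $j,k,n,K$. Both may change between occurrences. Integrals without a domain are taken over $\IR^2$. We write $\nabla^\perp=(-\partial_2,\partial_1)$, $(f\otimes g)_{ij}=f_ig_j$, $(\nabla f)_{ij}=\partial_jf_i$, and $\Lp^2_s:=\Lp^2(\IR^2,\jx^s\dd x)$. When convenient, $x$ is identified with $z=x_1+\ii x_2=r\e^{\ii\vartheta}$ and a vector field $f$ with $f_1+\ii f_2$.

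\section{Proof of the Caccioppoli inequality modulo potential flows}

\noindent If $u$ grows linearly, then the singular integrals for $\phi$, $\nabla\phi$, and $\nabla^2\phi$ need not converge at infinity. We therefore need test functions that do not see harmonic polynomials of degree at most two. The weighted field $\jx^{-5}(u-\ell_0(u))$ has this property, and it remains to make it solenoidal.

We first record some standard estimates. Let $f$ be solenoidal with $|\curl f|\leq\Omega$, let $B$ be a ball of radius $r$, and let $p\geq2$. On $2B$ the field $f$ is the sum of the Biot--Savart field of $1_{2B}\curl f$ and a harmonic field. Hence, by the Calder\'on--Zygmund inequality,
\begin{align}\label{Eq: Local}
\frac1r\sup_B|f|+\frac1p\Big(\fint_B|\nabla f|^p\dd x\Big)^{1/p}\leq C\Omega+\frac Cr\Big(\fint_{2B}|f|^2\dd x\Big)^{1/2}.
\end{align}
The measure $\mathrm{d}\mu_k:=(2\pi)^{-1}R_k\jx_k^{-3}\dd x$ has mass one, and $\|f\|_k=\sqrt{2\pi}\,\|f/\jx_k\|_{\Lp^2(\mu_k)}$. Summing~\eqref{Eq: Local} over the balls $B_j$, $j\geq k$, gives
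\begin{align}\label{Eq: Weighted gradient}
\|f\|_k\leq Cm_k(f),\qquad\|\nabla f\|_{\Lp^p(\mu_k)}\leq Cp\,(\Omega+m_k(f)).
\end{align}
The norms $\|\cdot\|_k$ and $\|\cdot\|_{k+1}$ are comparable, and $\|c+Sx\|_k$ is comparable to $|c|/R_k+|S|$. Let $\cC_0:=B_0$ and $\cC_k:=B_k\setminus B_{k-1}$ for $k\geq1$.

The next lemma takes the place of the non-local pressure estimate in~\cite[Sect.~2]{Tolksdorf}. It belongs to the weighted theory of McOwen~\cite{McOwen}, and we include the short proof.

\begin{lemma}\label{Lem: Pressure}
Let $g\in\Lp^2_7$ satisfy $\int gP\dd x=0$ for all harmonic polynomials $P$ of degree at most two. Then there is $\zeta$, depending linearly on $g$, with $\Delta\zeta=g$ and
\begin{align*}
\|\zeta\|_{\Lp^2_3}+\|\nabla\zeta\|_{\Lp^2_5}+\|\nabla^2\zeta\|_{\Lp^2_7}\leq C\|g\|_{\Lp^2_7}.
\end{align*}
\end{lemma}

\begin{proof}
Let $\zeta(x):=\frac1{2\pi}\int\log|x-y|\,g(y)\dd y$ and $g_j:=\|g\|_{\Lp^2(\cC_j)}$. For $x\neq0$ the moment conditions allow us to replace $\log|x-y|$ by
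\begin{align*}
\mathsf{k}(x,y):=\log\Big|1-\frac yx\Big|+\Re\Big(\frac yx+\frac{y^2}{2x^2}\Big).
\end{align*}
Let $x\in\cC_k$ with $k\geq1$. If $j\leq k-2$, then $|\mathsf{k}(x,y)|\leq C\e^{3(j-k)}$ for $y\in\cC_j$ by Taylor expansion. If $j\geq k-1$, then $\|\mathsf{k}(x,\cdot)\|_{\Lp^2(\cC_j)}\leq CR_j\e^{2(j-k)}$. For $x\in\cC_0$ the latter bound holds for the original kernel. Consequently,
\begin{align*}
\|\zeta\|_{\Lp^2(\cC_k)}\leq CR_k\sum_{j\geq0}R_j\min\{\e^{3(j-k)},\e^{2(j-k)}\}g_j,
\end{align*}
which is the same as
\begin{align*}
R_k^{3/2}\|\zeta\|_{\Lp^2(\cC_k)}\leq C\sum_{j\geq0}\e^{-|j-k|/2}R_j^{7/2}g_j.
\end{align*}
Young's convolution inequality gives the bound for $\zeta$. The derivatives are handled by summing the interior estimates
\begin{align*}
R_k\|\nabla\zeta\|_{\Lp^2(\cC_k)}+R_k^2\|\nabla^2\zeta\|_{\Lp^2(\cC_k)}\leq C\sum_{|j-k|\leq1}\big(\|\zeta\|_{\Lp^2(\cC_j)}+R_k^2g_j\big).
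\end{align*}
\end{proof}

In the rest of this section $\rho:=\jx^{-5}$. The following lemma will be applied both to solutions and to their differences.

\begin{lemma}\label{Lem: Energy}
Let $w$ have the continuity and boundedness properties of a solution and be solenoidal. Suppose that $w$ satisfies~\eqref{Eq: Weak form} with $u\otimes u$ replaced by a measurable tensor $G$ with $|G|\leq M\jx^2$. Put $v:=w-\ell_0(w)$. Then $\|v\|_0^2$ is absolutely continuous and, almost everywhere,
\begin{align*}
\frac12\ddt\|v\|_0^2+\nu\|\nabla v\|_0^2\leq\int G:\nabla(\rho v)\dd x+C\|G\|_{\Lp^2_{-7}}\|v\|_0+C\nu\|v\|_0^2.
\end{align*}
\end{lemma}

\begin{proof}
Let $V$ be the Hilbert space of solenoidal $\varphi\in\Lp^2_{-5}$ with $\nabla\varphi\in\Lp^2_{-3}$ that are orthogonal to $\cH$ in $\Lp^2_{-5}$. By~\eqref{Eq: Weighted gradient} and dominated convergence, $v\in\Lp^\infty(0,T;V)\cap\Cs([0,T];\Lp^2_{-5})$.

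Given $\varphi\in V$, put $g:=\dv(\rho\varphi)=\nabla\rho\cdot\varphi$. Then $\|g\|_{\Lp^2_7}\leq C\|\varphi\|_0$. For harmonic $P$ of degree at most two we have $\nabla P\in\cH$, so that $\int gP\dd x=-\int\rho\varphi\cdot\nabla P\dd x=0$. Let $\zeta$ be given by Lemma~\ref{Lem: Pressure} and set
\begin{align*}
\Phi:=\rho\varphi-\nabla\zeta.
\end{align*}
This field is solenoidal and $\|\Phi\|_{\Lp^2_5}+\|\nabla\Phi\|_{\Lp^2_7}\leq C\|\varphi\|_V$. Write $\Phi=\nabla^\perp\psi$ and let $\psi_n$ be the mean of $\psi$ on $\cC_{n+1}$. By Poincar\'e's inequality on $\cC_{n+1}$, the fields $\nabla^\perp((1-\chi_n)(\psi-\psi_n))$ converge to $\Phi$ in these two norms. Since $w\in\Lp^2_{-5}$ and $G,\nabla w\in\Lp^2_{-7}$, a mollification shows that $\Phi$ may be used as a test function.

Approximating $\zeta$ by $(1-\chi_n)\zeta$ and using $\dv(w)=0$, we find $\int w\cdot\nabla\zeta\dd x=0$ and $\int\nabla w:\nabla^2\zeta\dd x=0$. Moreover, $\ell_0(w)$ is orthogonal to $\varphi$, and its constant gradient integrates to zero against $\nabla(\rho\varphi)$. Hence
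\begin{align*}
\int(v(t)-v(0))\cdot\varphi\,\rho\dd x=\int_0^t\!\!\int\big((G-\nu\nabla v):\nabla(\rho\varphi)-G:\nabla^2\zeta\big)\dd x\dd\tau.
\end{align*}
It follows that $v'\in\Lp^\infty(0,T;V^*)$, where the pivot space is the closure of $V$ in $\Lp^2_{-5}$. By the Lions--Magenes lemma~\cite[Ch.~III, Lem.~1.2]{Temam}, $\frac12\ddt\|v\|_0^2$ equals the inner integral on the right with $\varphi=v(t)$. To conclude, use $\|\nabla^2\zeta\|_{\Lp^2_7}\leq C\|v\|_0$, the identity
\begin{align*}
\int\nabla v:\nabla(\rho v)\dd x=\|\nabla v\|_0^2-\frac12\int|v|^2\Delta\rho\dd x,
\end{align*}
and $|\Delta\rho|\leq C\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm: Caccioppoli}]
The field $R_k^{-1}u(t,R_kx)$ is a solution with viscosity $\nu R_k^{-2}$, so we may take $k=0$. Let $\ell:=\ell_0(u)$ and $v:=u-\ell$. Then $|\nabla\ell|+m_0(\ell)\leq C\|u\|_0\leq Cm_0(u)$. Because $\dv(\ell\otimes\ell)=\frac12\nabla|\ell|^2$ is a gradient, Lemma~\ref{Lem: Energy} applies with
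\begin{align*}
G:=u\otimes u-\ell\otimes\ell=v\otimes u+\ell\otimes v.
\end{align*}
We have $\|G\|_{\Lp^2_{-7}}\leq Cm_0(u)\|v\|_0$. An integration by parts, whose boundary terms on $\partial B(0,R)$ are $O(R^{-1})$, yields
\begin{align*}
\int G:\nabla(\rho v)\dd x=\frac12\int|v|^2u\cdot\nabla\rho\dd x-\int\rho\,(v\cdot\nabla\ell)\cdot v\dd x\leq Cm_0(u)\|v\|_0^2.
\end{align*}
This proves the first inequality, and~\eqref{Eq: Gronwall} follows by Gr\"onwall's lemma.
\end{proof}

For differences of solutions we combine Lemma~\ref{Lem: Energy} with the argument of Yudovich~\cite{Yudovich}. Let $\Theta(s):=s\log(\e+1/s)$ and $\Theta(0):=0$. This function is increasing.

\begin{lemma}\label{Lem: Difference}
Let $u$ and $\tilde u$ be solutions on $[0,T]$ with $u(0)=\tilde u(0)$, and let $w:=u-\tilde u$. Then $E_k(w(t))\leq M\int_0^t\Theta(\|w\|_k)\dd\tau$ for all $k$ and $t$.
\end{lemma}

\begin{proof}
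The rescaling above increases neither $m_0$, nor the vorticity bound, nor the viscosity. So let $k=0$, $d:=\|w\|_0$, $\ell:=\ell_0(w)$, and $v:=w-\ell$. Apply Lemma~\ref{Lem: Energy} with $G:=w\otimes u+\tilde u\otimes w$. Then $\|G\|_{\Lp^2_{-7}}\leq Md$ and
\begin{align*}
\int G:\nabla(\rho v)\dd x&=\frac12\int|v|^2u\cdot\nabla\rho\dd x-\int\rho\,(u\cdot\nabla\ell+w\cdot\nabla\tilde u)\cdot v\dd x\\
&\leq(Md+\|w\cdot\nabla\tilde u\|_0)\|v\|_0.
\end{align*}
As $w/\jx$ is bounded, H\"older's inequality and~\eqref{Eq: Weighted gradient} give for $p\geq4$
\begin{align*}
\|w\cdot\nabla\tilde u\|_0\leq C\|w/\jx\|_{\Lp^{2p/(p-2)}(\mu_0)}\|\nabla\tilde u\|_{\Lp^p(\mu_0)}\leq Mp\,d^{1-2/p}.
\end{align*}
The choice $p=4\log(\e+1/d)$ leads to $\ddt\|v\|_0^2\leq M\Theta(d)\|v\|_0$, and the claim follows.
\end{proof}

\section{A digression on the strain created by large scales}

\noindent Theorem~\ref{Thm: Caccioppoli} says nothing about the affine part of $u$, to which we turn now. In complex notation the elements of $\cH$ are $c+\overline{\varsigma z}$ with $c,\varsigma\in\IC$. Define the \emph{strain of $f$ at the scale $k$} and its increments by
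\begin{align*}
\sigma_k(f):=\frac1{2\pi}\int\overline f\;\frac{\partial_r\chi_k}{rz}\dd x,\qquad\delta_k(f):=\sigma_k(f)-\sigma_{k+1}(f).
\end{align*}
Then $\sigma_k(c+\overline{\varsigma z})=\varsigma$ and $|\sigma_k(f)|\leq C\|f\|_k$. In particular, $\sigma_k=\sum_{j\geq k}\delta_j$ for admissible solutions. Let $\theta_k:=\chi_k-\chi_{k+1}$. This function is supported in $\overline{B_{k+2}}\setminus B_k$ and satisfies $\int_0^\infty\theta_k\dd r/r=1$. We have $\partial_{\bar z}(\theta_kz^{-2})=\partial_r\theta_k/(2rz)$, and $\partial_{\bar z}\overline f=-\frac\ii2\curl f$ for solenoidal $f$. An integration by parts thus gives
\begin{align}\label{Eq: Increment}
\delta_k(f)=\int\psi_k\curl f\dd x,\qquad\text{where}\quad\psi_k:=\frac{\ii\,\theta_k}{2\pi z^2}.
\end{align}

We call a smooth complex function $\psi$ a \emph{$k$-bump of size $N$} if it is supported in $B(0,NR_k)$ and $|\nabla^i\psi|\leq NR_k^{-2-i}$ for $0\leq i\leq3$. The functions $\psi_k$, $R_k\nabla\psi_k$, $\bar z\partial_z\psi_k$, and $z\partial_{\bar z}\psi_k$ are $k$-bumps of absolute size. For a $k$-bump of size $N$ and solenoidal $f,g\in\mathrm{H}^1_{\mathrm{loc}}$ we have
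\begin{align}
\Big|\int\psi\curl f\dd x\Big|+R_k^2\Big|\int\Delta\psi\curl f\dd x\Big|&\leq C_NE_k(f),\label{Eq: Linear}\\
\Big|\int(f\curl g+g\curl f)\cdot\nabla\psi\dd x\Big|&\leq C_N\|f\|_k\|g\|_k.\label{Eq: Bilinear}
\end{align}
For~\eqref{Eq: Linear}, replace $f$ by $f-\ell_k(f)$ and integrate by parts. For~\eqref{Eq: Bilinear}, polarize the identity $\dv(f\curl f)=\curl\dv(f\otimes f)$ and move both derivatives onto $\psi$.

The first lemma recovers a field from the numbers $E_k$ and $\sigma_k$.

\begin{lemma}\label{Lem: Kinematic}
Let $f$ be solenoidal with $|\curl f|\leq\Omega$, $m_0(f)<\infty$, and $\int_{B_K}f\dd x=0$. Write $\ell_k(f)=c_k+\overline{\varsigma_kz}$. Then for $k\geq K$
\begin{gather}
|\varsigma_k-\sigma_k|+|\delta_k|\leq CE_k,\qquad|c_k|\leq CR_k\sum_{j=K}^k\e^{j-k}E_j,\label{Eq: Affine part}\\
\sup_{B_k}|f-\overline{\sigma_kz}|\leq CR_k\big(E_k+\sqrt{\Omega E_k}\big),\label{Eq: Sup}\\
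m_k\leq C\sup_{j\geq k}\big(|\sigma_j|+E_j+\sqrt{\Omega E_j}\big).\label{Eq: m}
\end{gather}
\end{lemma}

\begin{proof}
Let $v_k:=f-\ell_k(f)$. The first bound follows from $\sigma_k-\varsigma_k=\sigma_k(v_k)$ and from~\eqref{Eq: Increment} and~\eqref{Eq: Linear}. The normalization gives $c_k=-\fint_{B_K}v_k\dd x$, so $|c_K|\leq CR_KE_K$. Moreover,
\begin{align*}
|c_j-c_{j-1}|\leq CR_j\|v_j-v_{j-1}\|_j\leq CR_j(E_j+E_{j-1}),
\end{align*}
and summation completes the proof of~\eqref{Eq: Affine part}.

For $x\in B_k$ and $0<r\leq R_k$, estimate~\eqref{Eq: Local} gives $|v_k(x)|\leq C(r\Omega+R_k^2E_k/r)$. Optimizing in $r$ bounds $|v_k|$ on $B_k$ by the right-hand side of~\eqref{Eq: Sup}. The same bound then holds for $|c_k|$, and~\eqref{Eq: Sup} follows. Finally,~\eqref{Eq: m} is~\eqref{Eq: Sup} applied on $B_k$ and on the annuli $\cC_j$, $j>k$.
\end{proof}

Testing~\eqref{Eq: Weak form} with $\nabla^\perp\psi$ gives the vorticity equation
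\begin{align}\label{Eq: Vorticity}
\ddt\int\omega\psi\dd x=\int\omega\,(\partial_t\psi+u\cdot\nabla\psi+\nu\Delta\psi)\dd x
\end{align}
for compactly supported $\psi$ that are smooth in $x$ and $\Cs^1$ in $t$. Up to quadratic errors, the vorticity at the scale $k$ is moved by $\ell_k$ alone.

\begin{lemma}\label{Lem: Moments}
Let $u$ be a solution and let $\psi$ be a time-independent $k$-bump of size $N$. Then
\begin{align}
\Big|\ddt\int\omega\psi\dd x-\int\omega\,\ell_k\cdot\nabla\psi\dd x\Big|&\leq C_NE_k(E_k+\nu R_k^{-2}),\label{Eq: Fine}\\
\Big|\ddt\int\omega\psi\dd x\Big|&\leq C_NE_k(m_k+\nu R_k^{-2}).\label{Eq: Rough}
\end{align}
\end{lemma}

\begin{proof}
Write $u=\ell_k+v$, so that $\omega=\curl v$. Then~\eqref{Eq: Fine} follows from~\eqref{Eq: Vorticity},~\eqref{Eq: Linear}, and~\eqref{Eq: Bilinear} with $f=g=v$. For~\eqref{Eq: Rough}, use~\eqref{Eq: Bilinear} also with $f=\ell_k$ and $g=v$, and note that $E_k+\|\ell_k\|_k\leq Cm_k$.
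\end{proof}

\section{A look at a Volterra inequality with infinitely many scales}

\noindent The strain at the scale $k$ is driven by all larger scales, with coefficients of size $\log j/j$. These are not summable, and Gr\"onwall's lemma does not apply. The remedy is a weight whose exponent decreases in time, a device that is also used in~\cite{CobbKoch}. Let $0<\gamma\leq1$, $T_0>0$, and $\gamma(t):=\gamma(1-t/(2T_0))$. For $0\leq t\leq T_0$ and $k\geq3$, integration gives
\begin{align}\label{Eq: Losing}
\log k\int_0^tk^{-\gamma(\tau)}\dd\tau\leq\frac{2T_0}\gamma k^{-\gamma(t)},\qquad\sum_{j\geq k}\frac{\log j}j\int_0^tj^{-\gamma(\tau)}\dd\tau\leq\frac{CT_0}{\gamma^2}k^{-\gamma(t)}.
\end{align}

\begin{lemma}\label{Lem: Volterra}
Let $K\geq3$ and $M,\gamma>0$. Let $d_k:[0,T]\to[0,\infty)$, $k\geq K$, be measurable with $d_k\leq Mk^{-\gamma}$ and
\begin{align*}
d_k(t)\leq M\int_0^t\Big(\sum_{j=K}^k\e^{j-k}\Theta(d_j)+\sum_{j\geq k}\frac{\log j}jd_j\Big)\dd\tau\qquad(0\leq t\leq T).
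\end{align*}
Then all $d_k$ vanish.
\end{lemma}

\begin{proof}
We may assume $\gamma\leq1$. For $t\leq\min\{T_0,T\}$ put $\cN(t):=\sup_{\tau\leq t}\sup_{k\geq K}k^{\gamma(\tau)}d_k(\tau)$, which is at most $M$. Since $\Theta$ is increasing,
\begin{align*}
\Theta(d_j(\tau))\leq j^{-\gamma(\tau)}\big(\Theta(\cN(\tau))+\gamma\,\cN(\tau)\log j\big).
\end{align*}
Insert this into the hypothesis and use~\eqref{Eq: Losing} together with $\sum_{j=K}^k\e^{j-k}j^{-\gamma(t)}\leq Ck^{-\gamma(t)}$. The result is
\begin{align*}
\cN(t)\leq CM\int_0^t\Theta(\cN)\dd\tau+CMT_0\gamma^{-2}\cN(t).
\end{align*}
For $T_0:=\gamma^2/(2CM)$ the last term can be absorbed. Osgood's lemma yields $\cN=0$. Finitely many repetitions cover $[0,T]$.
\end{proof}

Let $u_0$ be solenoidal with bounded vorticity and let $\kappa(u_0)<\kappa'<\infty$. Treating $|x|\leq R_k^{1/2}$ and $|x|\geq R_k^{1/2}$ separately, one finds
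\begin{align}\label{Eq: Data}
m_k(u_0)\leq3\kappa'\frac{\log k}k\qquad\text{for large }k.
\end{align}

\begin{proposition}\label{Prop: Uniqueness}
If $\kappa(u_0)<\infty$, then any two admissible solutions on $[0,T]$ with initial velocity $u_0$ are equivalent.
\end{proposition}

\begin{proof}
Let $u$ and $\tilde u$ be the $3$-normalized representatives, $w:=u-\tilde u$, and $d_k:=\|w\|_k$. Then $w(0)=0$ and $d_k\leq Mk^{-\gamma}$ for some $\gamma>0$. By~\eqref{Eq: Gronwall} and~\eqref{Eq: Data} we have $E_k(u)+E_k(\tilde u)\leq M\log k/k$ on $[0,T]$. By~\eqref{Eq: Affine part},
\begin{align*}
d_k\leq C\sum_{j=3}^k\e^{j-k}E_j(w)+C\sum_{j\geq k}|\delta_j(w)|.
\end{align*}
In view of Lemmas~\ref{Lem: Difference} and~\ref{Lem: Volterra}, it suffices to show that
\begin{align}\label{Eq: Increment of difference}
|\delta_k(w(t))|\leq M\frac{\log k}k\int_0^td_k\dd\tau.
\end{align}

Write $u=\ell+v$ and $\tilde u=\tilde\ell+\tilde v$ with $\ell:=\ell_k(u)$ and $\tilde\ell:=\ell_k(\tilde u)$. Fix $t$ and solve $\partial_\tau\psi+\ell\cdot\nabla\psi=0$ on $[0,t]$ with $\psi(t)=\psi_k$. Since $\ell$ is affine and $\|\ell\|_k\leq M$, each $\psi(\tau)$ is a $k$-bump of size $M$. By~\eqref{Eq: Vorticity},
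\begin{align*}
\frac{\mathrm{d}}{\mathrm{d}\tau}\int\psi\curl w\dd x=\int\big(v\curl v-\tilde v\curl\tilde v+(\ell-\tilde\ell)\curl\tilde v\big)\cdot\nabla\psi\dd x+\nu\int\Delta\psi\curl w\dd x.
\end{align*}
Apply~\eqref{Eq: Bilinear} to the pairs $(v-\tilde v,\frac12(v+\tilde v))$ and $(\ell-\tilde\ell,\tilde v)$, and~\eqref{Eq: Linear} to the last term. As $\ell_k$ is an orthogonal projection, $\|v-\tilde v\|_k$ and $\|\ell-\tilde\ell\|_k$ are at most $d_k$. So the right-hand side is bounded by $M(E_k(u)+E_k(\tilde u)+\nu R_k^{-2})d_k$. Together with~\eqref{Eq: Increment} this proves~\eqref{Eq: Increment of difference}.
\end{proof}

We turn to the approximations $u^n$. The datum $u_0^n$ equals $u_0$ on $B_n$ and vanishes outside $B_{n+1}$. On $B_{n+1}$ we have $|u_0|+|\Psi_0|/R_n\leq CR_nm_n(u_0)$. With~\eqref{Eq: Data} it follows, for all large $k$ and $n$, that
\begin{align}\label{Eq: Truncation}
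m_k(u_0^n)\leq C\kappa'\frac{\log k}k\min\{1,\e^{(n-k)/2}\},\qquad\|\curl u_0^n\|_{\Lp^\infty}\leq\|\omega_0\|_{\Lp^\infty}+Cm_n(u_0).
\end{align}
By the classical theory~\cite{MajdaBertozzi,Yudovich}, the finite-energy solution $u^n$ exists globally, is continuous and bounded, and satisfies $\|\curl u^n(t)\|_{\Lp^\infty}\leq\|\curl u_0^n\|_{\Lp^\infty}$. We let $\Omega$ be a common bound for these vorticities. From now on $u^n$ denotes the $K$-normalized representative, with $K$ to be chosen and $n\geq K$. It is still bounded on compact time intervals. The normalization changes neither $E_k(0)$ nor $\sigma_k(0)$, so these are at most $Cm_k(u_0^n)$.

\begin{lemma}\label{Lem: Compactness}
Let $\kappa(u_0)<\infty$. Suppose that $m_k(u^n(t))\leq Mk^{-\gamma}$ for some $\gamma>0$, all $k,n\geq K$, and all $t\in[0,T]$. Then $u^n$ converges locally uniformly on $[0,T]\times\IR^2$ to the $K$-normalized admissible solution $u$, and $\|\omega(t)\|_{\Lp^\infty}\leq\|\omega_0\|_{\Lp^\infty}$.
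\end{lemma}

\begin{proof}
Consider the set of solenoidal $f$ with $\int_{B_K}f\dd x=0$, $|\curl f|\leq\Omega$, and $m_k(f)\leq Mk^{-\gamma}$ for $k\geq K$. By~\eqref{Eq: Local} it is compact for locally uniform convergence. By Liouville's theorem, $\curl$ is injective on it. Hence its topology is generated by countably many functionals $f\mapsto\int\psi\curl f\dd x$ with $\psi\in\Cs_c^\infty$. Along $u^n$ each of these is Lipschitz in $t$, uniformly in $n$, by~\eqref{Eq: Vorticity}. The Arzel\`a--Ascoli theorem provides locally uniformly convergent subsequences. Every limit is a $K$-normalized admissible solution, and it obeys the vorticity bound by~\eqref{Eq: Truncation}. Proposition~\ref{Prop: Uniqueness} shows that the whole sequence converges.
\end{proof}

\section{Proofs of Theorems~\ref{Thm: Blow-up} and~\ref{Thm: Threshold}}

\noindent Both theorems are now reduced to bounds on the strain. We begin with Theorem~\ref{Thm: Threshold}, where the rough estimate~\eqref{Eq: Rough} suffices.

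\begin{proof}[Proof of Theorem~\ref{Thm: Threshold}]
Let $\kappa'>\kappa(u_0)$, $T:=c/\kappa'$, and $\gamma(t):=\frac14(1-t/(2T))$. For $n\geq K$ the function
\begin{align*}
\cN(t):=\sup_{k\geq K}k^{\gamma(t)}m_k(u^n(t))
\end{align*}
is continuous on $[0,T]$, because $u^n$ is continuous and bounded. Suppose that $\cN\leq1$ on $[0,t)$, a condition which is void for $t=0$. If $K$ is large, then $\nu R_k^{-2}\leq k^{-1/4}$ and $\Sigma_k(t)\leq2TK^{-1/8}\leq1$ for $k\geq K$. By~\eqref{Eq: Gronwall} and~\eqref{Eq: Truncation}, $E_k\leq C\kappa'\log k/k$ on $[0,t]$. Now~\eqref{Eq: Increment},~\eqref{Eq: Rough}, and~\eqref{Eq: Losing} give
\begin{align*}
|\sigma_k(t)|\leq|\sigma_k(0)|+C\kappa'\sum_{j\geq k}\frac{\log j}j\int_0^tj^{-\gamma(\tau)}\dd\tau\leq C\kappa'\frac{\log k}k+C\kappa'Tk^{-\gamma(t)}.
\end{align*}
By~\eqref{Eq: m},
\begin{align*}
m_k(t)\leq Cc\,k^{-\gamma(t)}+M\Big(\frac{\log k}k\Big)^{1/2}\qquad(k\geq K).
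\end{align*}
Fix $c:=1/(4C)$. For large $K$, independent of $n$, we obtain $\cN(t)\leq1/2$. By continuity, $\cN\leq1$ on $[0,T]$, and Lemma~\ref{Lem: Compactness} provides an admissible solution on $[0,T]$. By Proposition~\ref{Prop: Uniqueness}, the $0$-normalized representatives belonging to different $\kappa'$ extend each other. Let $\kappa'\downarrow\kappa(u_0)$.
\end{proof}

We come to the blow-up. If $u$ is a solution with viscosity $\nu$, then $\lambda u(\lambda t,x)$ is one with viscosity $\lambda\nu$. We may therefore assume $T=1/2$. Put $\eps:=(1-2\beta)/4\in(0,1/4)$ and
\begin{align*}
L(s):=\log s-\Big(\frac32-\beta\Big)\log\log s,\qquad A(s):=\frac12L(s)^2\qquad(s\geq3).
\end{align*}
Choose $a\in\Cs^\infty(\IR)$ with $a=0$ on $(-\infty,0]$ and $a=A'$ on $[3,\infty)$, and write $a_k:=a(k)$. Then $a(s)\sim\log s/s$ as $s\to\infty$. For large $s$ the function $a$ is decreasing and $|a'(s)|+|a''(s)|\leq Ma(s)/s$. The datum is
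\begin{align}\label{Eq: U0}
U_0:=\nabla^\perp\Big[a(\log r)\Big(\frac{r^2}{12}\sin4\vartheta-\Lambda x_1x_2\Big)\Big].
\end{align}
The first summand is the amplifier described in the introduction, and the second one is the seed. The number $\Lambda\geq1$ will be an absolute constant, and $M$ may depend on it. The field $U_0$ is smooth, $\nabla U_0=O(a(\log r))$, and $\kappa(U_0)\leq C\Lambda$. Let $u_0=U_0+w_0$ be as in the theorem.

The field $W:=\nabla^\perp(\frac1{12}r^2\sin4\vartheta)$ is homogeneous of degree one and $\curl W=-\sin4\vartheta$. It is invariant under the rotation by $\pi/2$, which reverses the sign of $\sigma_k$. So $\sigma_k(W)=0$. Further, $-\nabla^\perp(x_1x_2)=\bar z$. We claim that for large $k$
\begin{align}\label{Eq: Frozen data}
\|u_0-a_k(W+\Lambda\bar z)\|_k\leq Ma_k/k.
\end{align}
Indeed, $w_0$ and the ball $B(0,R_k^{1/2})$ contribute exponentially small terms. Outside this ball,
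\begin{align*}
|U_0-a_k(W+\Lambda\bar z)|\leq Mr\,(1+|\log r-k|)\,a_k/k,
\end{align*}
and $\log r-k$ is bounded in $\Lp^2(\mu_k)$ uniformly in $k$. With the absolute constant $C_0:=\|W\|_0+1$, we deduce for large $k$ that
\begin{align}\label{Eq: Initial values}
E_k(u_0)\leq C_0a_k,\qquad|\sigma_k(u_0)-\Lambda a_k|\leq a_k.
\end{align}

The next lemma is the rigorous form of the heuristic equation for the strain.

\begin{lemma}\label{Lem: Strain equation}
There is an absolute constant $C_1$ such that the following holds for every $C_*\geq1$ and all sufficiently large $K$. Let $u$ be a $K$-normalized solution on $[0,t]$ with
\begin{align}\label{Eq: Bootstrap}
\Sigma_j(t)\leq(\log j)^{-1-2\eps}\qquad(j\geq K)
\end{align}
and $E_j(0)\leq C_*a_j$ for $j\geq K$. If $k\geq K$ and $\omega(0)=\curl u_0$ on $B_{k+2}$, then on $[0,t]$
\begin{align*}
|\delta_k'-a_k\overline{\sigma_k}|\leq M(\log k)^{-1-2\eps}a_k|\sigma_k|+C_1C_*^2a_k^2.
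\end{align*}
Here $M$ depends only on $C_*$ and $u_0$.
\end{lemma}

\begin{proof}
By~\eqref{Eq: Gronwall} we have $E_j\leq CC_*a_j$ on $[0,t]$ for $j\geq K$. Write $\ell_k=c_k+\overline{\varsigma_kz}$. Then~\eqref{Eq: Affine part} gives $|c_k|/R_k+|\varsigma_k-\sigma_k|\leq CC_*a_k$. Define
\begin{align*}
q_k(f):=\int\bar z\,\partial_z\psi_k\curl f\dd x,\qquad\tilde q_k(f):=\int z\,\partial_{\bar z}\psi_k\curl f\dd x.
\end{align*}
Both are bounded by $CE_k(f)$, by~\eqref{Eq: Linear}. Since $\ell_k\cdot\nabla=c_k\cdot\nabla+\overline{\varsigma_k}\,\bar z\partial_z+\varsigma_kz\partial_{\bar z}$, and $\nu R_k^{-2}\leq a_k$ for large $K$, we infer from~\eqref{Eq: Increment},~\eqref{Eq: Linear}, and~\eqref{Eq: Fine} that
\begin{align}\label{Eq: Strain with q}
|\delta_k'-q_k\overline{\sigma_k}-\tilde q_k\sigma_k|\leq C_1C_*^2a_k^2.
\end{align}

It remains to identify the coefficients. A computation shows that
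\begin{align*}
\bar z\,\partial_z\psi_k=\frac\ii{2\pi r^2}\Big(\frac{r\partial_r\theta_k}2-2\theta_k\Big)\e^{-4\ii\vartheta},\qquad z\,\partial_{\bar z}\psi_k=\frac{\ii\,\partial_r\theta_k}{4\pi r}.
\end{align*}
From $\int_0^{2\pi}(-\sin4\vartheta)\e^{-4\ii\vartheta}\dd\vartheta=\ii\pi$ and $\int_0^\infty\theta_k\dd r/r=1$ we get $q_k(W)=1$ and $\tilde q_k(W)=0$. The functionals $q_k$ and $\tilde q_k$ depend only on the vorticity in $B_{k+2}$. So~\eqref{Eq: Frozen data} yields $|q_k(0)-a_k|+|\tilde q_k(0)|\leq Ma_k/k$. By~\eqref{Eq: Rough}, they vary by at most $CC_*a_k\Sigma_k(t)$ on $[0,t]$. Now combine~\eqref{Eq: Bootstrap} and~\eqref{Eq: Strain with q}.
\end{proof}

The model equation $\partial_t\sigma=\int_A^\infty\sigma\dd A'$ has the solutions $\exp(t/\lambda-\lambda A)$, $\lambda>0$. We superpose them to obtain barriers. For large $k$ and $0\leq t<T$ let
\begin{align*}
A_k^\pm:=A(k)\pm(\log k)^{1-\eps},\qquad y_k^\pm(t):=\int_0^1\exp\Big(-\frac{T-t}\lambda-\lambda A_k^\pm\Big)\frac{\mathrm{d}\lambda}{\lambda^{1+\beta}},
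\end{align*}
and put $\eta_k:=\frac12(\log k)^{-1-\eps}$.

\begin{lemma}\label{Lem: Barriers}
For large $k$ the functions $y_k^\pm$ are decreasing in $k$, satisfy $0<y_k^+\leq y_k^-$, and have the following properties.
\begin{enumerate}
\item $\partial_ty_k^+\geq\sum_{j\geq k}(1+\eta_j)a_jy_j^+$ and $\partial_ty_k^-\leq\sum_{j\geq k}(1-\eta_j)a_jy_j^-$.
\item $2a_k\leq y_k^\pm(0)\leq3a_k$.
\item $\int_0^Ty_k^+\dd t\leq M(\log k)^{-1-4\eps}$.
\item For every $T'<T$ there is $\gamma>0$ with $\sup_{t\leq T'}y_k^\pm(t)=O(k^{-\gamma})$.
\item For fixed $k$, $(T-t)^\beta y_k^\pm(t)$ has a finite positive limit as $t\to T$.
\end{enumerate}
\end{lemma}

\begin{proof}
The increments $D_k^\pm:=A_{k+1}^\pm-A_k^\pm$ satisfy
\begin{align*}
D_k^\pm=a_k\big(1\pm(1-\eps+o(1))(\log k)^{-1-\eps}\big).
\end{align*}
Since $1-\eps>3/4$, we have $D_k^+-(D_k^+)^2\geq(1+\eta_k)a_k$ and $0<D_k^-\leq(1-\eta_k)a_k$ for large $k$. This gives the monotonicity in $k$, and $y_k^+\leq y_k^-$ holds because $A_k^+\geq A_k^-$. Differentiation in $t$ produces the factor $\lambda^{-1}$ under the integral, and
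\begin{align*}
\frac{\e^{-\lambda A_k^\pm}}\lambda=\sum_{j\geq k}\frac{1-\e^{-\lambda D_j^\pm}}\lambda\,\e^{-\lambda A_j^\pm}.
\end{align*}
As $D-D^2\leq(1-\e^{-\lambda D})/\lambda\leq D$ for $D>0$ and $0<\lambda\leq1$, we obtain~(1).

For~(2), let $b:=(2A_k^\pm)^{1/2}=L(k)+o(1)$ and substitute $\lambda=s/b$. Since $T=1/2$, Laplace's method gives
\begin{align*}
y_k^\pm(0)=b^\beta\int_0^b\e^{-\frac b2(s+\frac1s)}\frac{\mathrm{d}s}{s^{1+\beta}}\sim\sqrt{2\pi}\,b^{\beta-1/2}\e^{-b}\sim\sqrt{2\pi}\,\frac{\log k}k,
\end{align*}
and $2<\sqrt{2\pi}<3$. For~(3), integrate in $t$ first:
\begin{align*}
\int_0^Ty_k^+\dd t\leq\int_0^1\lambda^{-\beta}\e^{-\lambda A_k^+}\dd\lambda\leq C(A_k^+)^{\beta-1}\leq M(\log k)^{2\beta-2},
\end{align*}
where $2\beta-2=-1-4\eps$. Property~(4) follows from $\tau/\lambda+\lambda A_k^\pm\geq\tau/(2\lambda)+b\sqrt\tau$ with $\tau=T-T'$. For~(5), substitute $\lambda=(T-t)s$ and use dominated convergence.
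\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm: Blow-up}]
Set $C_2:=C_1C_0^2$ and $\Lambda:=C_2+4$. Uniqueness is contained in Proposition~\ref{Prop: Uniqueness}. Below, $K$ is subject to finitely many largeness conditions, all in terms of constants that are independent of $K$ and $n$.

\subsection*{The upper bound}
We first work with $u^n$. By~\eqref{Eq: Truncation},
\begin{align*}
E_j(0)+|\sigma_j(0)|\leq Ma_j\min\{1,\e^{(n-j)/2}\}\qquad(j\geq K).
\end{align*}
Suppose that $u^n$ satisfies~\eqref{Eq: Bootstrap} for some $t<T$. By~\eqref{Eq: Gronwall}, the bound for $E_j$ persists on $[0,t]$ with a larger $M$. So~\eqref{Eq: Affine part} gives
\begin{align*}
|\sigma_k|\leq C\sum_{j\geq k}E_j\leq Ma_k\qquad(k\geq\max\{K,n-1\}).
\end{align*}
For $K\leq k\leq n-2$ we have $u_0^n=u_0$ on $B_{k+2}$, and Lemma~\ref{Lem: Strain equation} applies. For large $K$ it yields
\begin{align*}
|\delta_k'|\leq(1+\eta_k)a_kp_k,\qquad\text{where}\quad p_k:=|\sigma_k|+Ma_k.
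\end{align*}
For these $k$ we have $\sigma_k=\sigma_{n-1}+\sum_{j=k}^{n-2}\delta_j$. Hence there is $M_1$, independent of $K$ and $n$, such that
\begin{align*}
p_k(t')\leq M_1a_k+\int_0^{t'}\sum_{j=k}^{n-2}(1+\eta_j)a_jp_j\dd\tau\qquad(k\geq K,\ t'\leq t),
\end{align*}
where the sum is empty if $k\geq n-1$. By Lemma~\ref{Lem: Barriers}~(1) and~(2), the functions $M_1y_k^+$ satisfy the reverse inequalities. Gr\"onwall's lemma, applied to the finite sum $\sum_{k=K}^{n-2}(p_k-M_1y_k^+)_+$, shows that $p_k\leq M_1y_k^+$ for all $k\geq K$. Together with~\eqref{Eq: m} we obtain on $[0,t]$
\begin{align}\label{Eq: Upper bound}
|\sigma_k|\leq M_1y_k^+,\qquad m_k\leq M\big(y_k^++a_k^{1/2}\big)\qquad(k\geq K).
\end{align}
By Lemma~\ref{Lem: Barriers}~(3) it follows that, for large $K$ and $k\geq K$,
\begin{align*}
\Sigma_k(t)\leq M(\log k)^{-1-4\eps}\leq\tfrac12(\log k)^{-1-2\eps}.
\end{align*}
The function $t\mapsto\sup_{k\geq K}(\log k)^{1+2\eps}\Sigma_k(t)$ vanishes at $t=0$, and it is continuous because $u^n$ is bounded. Therefore~\eqref{Eq: Bootstrap} and~\eqref{Eq: Upper bound} hold for all $t<T$ and all $n\geq K$.

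By Lemma~\ref{Lem: Barriers}~(4) we can apply Lemma~\ref{Lem: Compactness} on every $[0,T']$ with $T'<T$. This produces the $K$-normalized admissible solution $u$ on $[0,T)$ and proves assertion~(1) of the theorem. The bounds~\eqref{Eq: Upper bound} pass to the limit, so $u$ also satisfies~\eqref{Eq: Bootstrap} for all $t<T$.

\subsection*{The lower bound}
All quantities now refer to $u$. By~\eqref{Eq: Initial values}, Lemma~\ref{Lem: Strain equation} applies with $C_*=C_0$ and all $k\geq K$. Put $\tilde p_k:=\Re\sigma_k-C_2a_k$. Since $|\sigma_k|\leq M_1y_k^+\leq M_1y_k^-$, we get for large $K$
\begin{align*}
\Re\delta_k'\geq a_k\tilde p_k-MM_1(\log k)^{-1-2\eps}a_ky_k^-\geq a_k\tilde p_k-\eta_ka_ky_k^-.
\end{align*}
By~\eqref{Eq: Initial values} and the choice of $\Lambda$, we have $\tilde p_k(0)\geq3a_k\geq y_k^-(0)$. Sum the last display over the scales $j\geq k$, integrate in time, and use Lemma~\ref{Lem: Barriers}~(1). This leads to
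\begin{align*}
y_k^-(t)-\tilde p_k(t)\leq\int_0^t\sum_{j\geq k}a_j(y_j^--\tilde p_j)\dd\tau\qquad(k\geq K).
\end{align*}
On $[0,T']$ all series converge absolutely and $d_k:=(y_k^--\tilde p_k)_+=O(k^{-\gamma})$ for some $\gamma>0$, by~\eqref{Eq: Upper bound} and Lemma~\ref{Lem: Barriers}~(4). As $a_j\leq2\log j/j$, Lemma~\ref{Lem: Volterra} shows that $d_k=0$. We conclude that
\begin{align*}
y_K^-(t)\leq|\sigma_K(t)|\leq M_1y_K^+(t)\qquad(0\leq t<T).
\end{align*}

Define $S(t)x:=\overline{\sigma_K(t)z}$. By Lemma~\ref{Lem: Barriers}~(5), $|S(t)|$ is comparable to $(T-t)^{-\beta}$ on $[0,T)$. Finally, $E_j\leq Ca_j$ on $[0,T)$ for $j\geq K$, by~\eqref{Eq: Gronwall},~\eqref{Eq: Initial values}, and~\eqref{Eq: Bootstrap}. Thus~\eqref{Eq: Affine part} and~\eqref{Eq: Sup} give for every $k\geq K$
\begin{align*}
\sup_{t<T}\,\sup_{x\in B_k}|u(t,x)-S(t)x|\leq CR_k\Big(\sqrt{\Omega a_k}+\sum_{j=K}^ka_j\Big)<\infty.
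\end{align*}
This is assertion~(2).
\end{proof}

\end{document}
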